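\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title{Algebraic hyperbolicity and\\ rationally connected orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The conjectures of Lang, Vojta and Demailly predict that a variety which is
algebraically hyperbolic outside a proper closed subset is of general type. We
prove this, in every dimension, for Galois covers of rationally connected
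varieties, for logarithmic pairs and Campana orbifolds on rationally connected
manifolds, and for orbifolds with big boundary on arbitrary projective
manifolds. On a rationally connected manifold the hyperbolicity constant gives
an explicit lower bound for the canonical volume.

The proof constructs curves of large degree and small Euler characteristic. We
compose a curve with the Frobenius in characteristic $p$, remove the
obstructions by attaching few rational curves, and lift the result to
characteristic zero. For a Calabi-Yau manifold with a rationally connected
finite quotient this yields maps of unbounded degree from curves of bounded
genus through a general point.
\end{abstract}

\setcounter{section}{-1}

\section{Introduction}

A compact Riemann surface is hyperbolic exactly if its canonical class is
ample. In higher dimension there are analytic, arithmetic and algebraic notions
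of hyperbolicity. Following Lang \cite{Lang} and Vojta \cite{Voj}, one expects
each of them, when required outside a proper closed subset, to characterize the
varieties of general type, see the survey \cite{Jav}. The algebraic notion is
due to Demailly \cite{Dem}. A projective manifold $X$ with an ample divisor $H$
is algebraically hyperbolic if there is an $\varepsilon>0$ with
\[
\varepsilon\deg f^{\ast}H\leq 2g(C)-2
\]
for all non-constant maps $f:C\rightarrow X$ from smooth projective curves.
Chen \cite{Chen} extended the definition to logarithmic pairs, and Rousseau
\cite{Rou} to the orbifolds $(Y,\Delta)$ of Campana \cite{Cam}. If curves in a
proper closed subset are exempted, one speaks of pseudo-algebraic
hyperbolicity. We are concerned with the following half of the expected
equivalence.

\begin{conjecture}\label{conj}
A pseudo-algebraically hyperbolic manifold, logarithmic pair or orbifold is of
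general type.
\end{conjecture}

This is an existence problem. If the canonical class is not big, one has to
find Zariski dense curves whose degree is large compared to their Euler
characteristic. On an abelian variety Demailly obtains them by composing one
curve with the multiplication maps. For projective surfaces the classification
reduces the problem to this case and to covering families of rational and
elliptic curves. In general there are no endomorphisms, and no such covering
families are known.

The analytic counterpart was settled recently. Compact Kobayashi hyperbolic
K\"{a}hler manifolds have ample canonical bundle by \cite{OAI}, and Qin and
Tian \cite{QT} remove the K\"{a}hler assumption. Kobayashi hyperbolicity
implies algebraic hyperbolicity, but the converse is a conjecture of Demailly,
so these results do not decide Conjecture \ref{conj}.\smallskip

Throughout, $Y$ is a complex projective manifold of dimension $n\geq1$ with an
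ample divisor $H$ and a simple normal crossing divisor $D=\sum_{j}D_{j}$, and
\[
\Delta=\sum\nolimits_{j}\left(1-\tfrac{1}{m_{j}}\right)D_{j},\qquad
m_{j}\in\{2,3,\ldots\}\cup\{\infty\}.
\]
Our results hold in every dimension and do not use the abundance conjecture.

\begin{itemize}
\item Conjecture \ref{conj} holds for $(Y,\Delta)$ if $Y$ is rationally
connected. If $\varepsilon$ is a hyperbolicity constant and $R$ is any very
free rational curve on $Y$, then
\[
(2\,D\cdot R)^{n}\vol(K_{Y}+\Delta)\geq\varepsilon^{n}H^{n}
\]
(Theorem \ref{thm rc}).

\item Conjecture \ref{conj} holds for $(Y,\Delta)$ if $Y$ is arbitrary and
$\Delta$ is big. No orbifold with $K_{Y}+\Delta\equiv0$ and $\Delta\neq0$ is
pseudo-algebraically hyperbolic (Theorem \ref{thm big}).

\item Conjecture \ref{conj} holds for a projective manifold $X$ with a finite
group of automorphisms $G$, provided $X/G$ is rationally connected or the
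ramification divisor of $X\rightarrow X/G$ is big (Theorem \ref{thm galois}).

\item If $K_{X}\equiv0$ and $X/G$ is rationally connected, then there are maps
of unbounded degree from curves of bounded genus through a general point of $X$
(Theorem \ref{thm cy}).
\end{itemize}

\noindent We do not prove the conjecture for arbitrary projective manifolds,
see Section \ref{Sec perspectives}.\smallskip

The idea is to let the Frobenius play the part of the multiplication maps. The
construction has four steps.

\begin{itemize}
\item Choose a curve $f:C\rightarrow Y$ along which all subsheaves of the
orbifold cotangent bundle have degree at most $\delta$. If $K_{Y}+\Delta$ is
not big, one can make $\delta/\deg f^{\ast}H$ arbitrarily small.

\item Reduce modulo $p$ and compose with the Frobenius of $C$. This multiplies
the degree by $p$ and keeps the genus and the punctures. The obstruction space
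of the new map has dimension at most $p\delta+O(1)$.

\item Attach two very free rational curves for each dimension of the
obstruction space. No orbifold condition is imposed on them, so each of them
costs at most $D\cdot R$ new punctures.

\item The resulting comb is unobstructed. Smooth it and lift it to
characteristic zero.
\end{itemize}

Several of these techniques are well known. The use of the Frobenius goes back
to Mori \cite{Mori}, and the smoothing of combs to Koll\'{a}r, Miyaoka and Mori
\cite{KMM} and to Graber, Harris and Starr \cite{GHS}. Hassett and Tschinkel
\cite{HT} use combs with tangency conditions, and Bogomolov, Hassett and
Tschinkel \cite{BHT} lift reducible curves from characteristic $p$. Closest to
our construction is the work of Jovinelly, Lehmann and Riedl \cite{JLR}, who
obtain free curves in characteristic zero by lifting compositions with the
Frobenius. For curves on Fano orbifolds see Lehmann and Tanimoto \cite{LT} and
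Chen and Tseng \cite{CT}. In the Fano case the tangent bundle is positive along
suitable curves, and the Frobenius alone kills the obstructions. We work at the
boundary of the pseudo-effective cone, where it does not, and the point is that
the remaining obstructions are few compared to the degree. The bound for
$\delta$ rests on the semipositivity theorem of Campana and P\u{a}un
\cite{CP19}.\medskip

The paper is divided as follows. Each result which we prove is stated at the
end of its proof.

\textbf{Section \ref{Sec prerequisites}.} We fix the notion of hyperbolicity,
state the results quoted from birational geometry, and bound the cohomology of
Frobenius pullbacks.

\textbf{Section \ref{Sec defect}.} We define the number $\delta$, the defect of
a curve, and find curves whose defect is controlled by a volume.

\textbf{Section \ref{Sec lifting}.} This section contains the lifting
construction.

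\textbf{Section \ref{Sec theorems}.} We deduce the four theorems.

\textbf{Sections \ref{Sec examples} and \ref{Sec perspectives}.} We give
examples and describe what remains open.

\section{Prerequisites\label{Sec prerequisites}}

\subsection{Orbifolds and punctured curves}

A pair $(Y,\Delta)$ as in the introduction is called an \textbf{orbifold}. It
is of \textbf{general type} if $K_{Y}+\Delta$ is big. The cases $\Delta=0$ and
$\Delta=D$ are those of manifolds and of logarithmic pairs. We write
$\Delta_{j}=(1-1/m_{j})D_{j}$ and agree that the only integer divisible by
$\infty$ is $0$.

\begin{definition}
A \textbf{punctured $\Delta$-curve} $(C,S,f)$ consists of a smooth connected
projective curve $C$, a finite set $S\subset C$ and a non-constant morphism
$f:C\rightarrow Y$ with $f(C)\not\subset D$, such that $m_{j}$ divides
$\operatorname{ord}_{x}f^{\ast}D_{j}$ for all $j$ and all $x\in C\setminus S$.
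We put $\chi(C,S)=2g(C)-2+|S|$.
\end{definition}

\begin{definition}\label{def hyp}
Let $\varepsilon>0$. The orbifold is \textbf{$\varepsilon$-hyperbolic} if there
are a constant $b\geq0$ and a countable union $\Xi$ of proper closed subsets of
$Y$ such that
\[
\varepsilon\deg f^{\ast}H\leq\chi(C,S)+b
\]
for all punctured $\Delta$-curves with $f(C)\not\subset\Xi$. It is
\textbf{pseudo-algebraically hyperbolic} if it is $\varepsilon$-hyperbolic for
some $\varepsilon>0$.
\end{definition}

This hypothesis is deliberately weak. A punctured $\Delta$-curve is a classical
orbifold morphism in the sense of \cite{Rou}, with multiplicity $\infty$ along
$S$. So both versions of algebraic hyperbolicity in \cite[Sec. 4]{Rou} imply
the condition of Definition \ref{def hyp}. By the Riemann-Hurwitz formula the
same is true for the definitions of Demailly and Chen.

\subsection{Some facts from birational geometry}

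A \textbf{boundary} is a $\QQ$-divisor $\Gamma=\sum\gamma_{i}G_{i}$ with simple
normal crossing support and $0\leq\gamma_{i}\leq1$. Given a boundary on $Y$,
there is a finite Galois cover $\pi:Y^{\prime}\rightarrow Y$ adapted to it, see
\cite[Sec. 5]{CP19}. Here $Y^{\prime}$ is smooth and all
$\gamma_{i}\pi^{\ast}G_{i}$ are integral. If $y_{1},\ldots,y_{n}$ are local
coordinates with $\Gamma=\sum\gamma_{i}\{y_{i}=0\}$, and $\beta_{i}$ is a local
equation of $\gamma_{i}\pi^{\ast}\{y_{i}=0\}$, then the
$\beta_{i}^{-1}\pi^{\ast}dy_{i}$ form a local basis of a vector bundle
$\Omega_{\Gamma}$ on $Y^{\prime}$, the \textbf{orbifold cotangent bundle}. Its
determinant is $\pi^{\ast}(K_{Y}+\Gamma)$.

\begin{theorem}\label{thm CP}
\cite[Thm. 1.3]{CP19} If $K_{Y}+\Gamma$ is pseudo-effective, then
$c_{1}(\mathcal{Q})\cdot\pi^{\ast}\alpha\geq0$ for every torsion free quotient
$\mathcal{Q}$ of $\Omega_{\Gamma}$ and every movable curve class $\alpha$ on
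$Y$.
\end{theorem}

\begin{theorem}\label{thm Flenner}
\cite{Fle} Let $\mathcal{G}$ be a torsion free sheaf on a normal complex
projective variety of dimension $n\geq2$, which is slope semistable with
respect to a very ample divisor $A$. For $l\gg0$ its restriction to a general
complete intersection of $n-1$ members of $|lA|$ is semistable.
\end{theorem}

A birational map $\phi:Y\dashrightarrow W$ to a normal projective variety is a
\textbf{birational contraction} if $\phi^{-1}$ contracts no divisor. In this
case $\phi^{-1}$ is an open immersion on an open set $W^{\circ}\subset W$ whose
complement has codimension at least two.

\begin{theorem}\label{thm BCHM}
\cite[Thm. 1.2]{BCHM} Let $\Gamma$ be a boundary with coefficients less than
$1$ such that $K_{Y}+\Gamma$ is big. Then $(Y,\Gamma)$ has a log canonical
model. In particular, there is a birational contraction
$\phi:Y\dashrightarrow W$ such that $A=\phi_{\ast}(K_{Y}+\Gamma)$ is an ample
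$\QQ$-Cartier divisor with $A^{n}=\vol(K_{Y}+\Gamma)$.
\end{theorem}

\begin{theorem}\label{thm relative}
\cite[Thm. 2.11]{CP15} Let $h:Y_{1}\rightarrow V$ be a surjective morphism of
projective manifolds with connected fibers, and $\Gamma_{1}$ a boundary on
$Y_{1}$. If $K_{Y_{1}}+\Gamma_{1}$ is pseudo-effective on a general fiber, then
$K_{Y_{1}/V}+\Gamma_{1}$ is pseudo-effective.
\end{theorem}

We also use that the volume is a continuous function on
$N^{1}(Y)_{\mathbb{R}}$, which is positive exactly on the open cone of big
classes \cite[Sec. 2.2]{Laz}.

\subsection{Vector bundles on curves and the Frobenius}

Let $E$ be a vector bundle of rank $N$ on a smooth projective curve $C$ of
genus $g$ over an algebraically closed field. We put
\[
\delta(E)=\max\{\deg\mathcal{F}\mid\mathcal{F}\subset E^{\ast}\text{ a
coherent subsheaf}\}\geq0.
\]
If $V_{1},V_{2},\ldots$ are the semistable quotients of the Harder-Narasimhan
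filtration of $E^{\ast}$, then $\delta(E)=\sum_{i}\max\{0,\deg V_{i}\}$.

Suppose that the characteristic is $p>0$ and that $C$ is defined over
$\mathbb{F}_{p}$, so the relative Frobenius is a morphism $F:C\rightarrow C$.
We recall an estimate from \cite{SB}. A proper non-zero step $\mathcal{W}$ of
the Harder-Narasimhan filtration of $F^{\ast}V_{i}$ is not preserved by the
canonical connection, since otherwise it would descend and destabilize $V_{i}$.
So there is a non-zero linear map
$\mathcal{W}\rightarrow(F^{\ast}V_{i}/\mathcal{W})\otimes\omega_{C}$, and
consecutive slopes of $F^{\ast}V_{i}$ differ by at most $2g-2$. For any point
$x\in C$ it follows that
\[
\mu_{\max}\left(F^{\ast}V_{i}\otimes\omega_{C}(x)\right)+1\leq
p\,\mu(V_{i})+2gN.
\]
Every bundle $V$ satisfies
$h^{0}(V)\leq\operatorname{rank}(V)\max\{0,\mu_{\max}(V)+1\}$, because it has
no sections vanishing on a divisor of degree greater than $\mu_{\max}(V)$.
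Summing over $i$ and applying Serre duality, we obtain:

\begin{lemma}\label{lem frobenius}
$h^{1}\left(C,F^{\ast}E(-x)\right)\leq p\,\delta(E)+2gN^{2}$.
\end{lemma}

\section{Curves of small defect\label{Sec defect}}

\subsection{The orbifold tangent bundle along a curve}

Call a non-constant morphism $f:C\rightarrow Y$ from a smooth connected
projective curve \textbf{admissible} if $f(C)\not\subset D$, the divisors
$f^{\ast}D_{j}$ are pairwise disjoint, and $f^{\ast}D_{j}$ is divisible by
$m_{j}$ whenever $m_{j}<\infty$. Then $f^{\ast}\Delta_{j}\leq f^{\ast}D_{j}$ is
an integral divisor. The surjections $T_{Y}\rightarrow\OO_{D_{j}}(D_{j})$
define a vector bundle
\begin{equation}\label{eq Ef}
E_{f}=\ker\Big(f^{\ast}T_{Y}\rightarrow\bigoplus\nolimits_{j}
f^{\ast}\OO_{Y}(D_{j})|_{f^{\ast}\Delta_{j}}\Big).
\end{equation}
Near a point of $f^{-1}(D_{j})$, choose coordinates with $D_{j}=\{y_{1}=0\}$
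and a local equation $\beta$ of $f^{\ast}\Delta_{j}$. Then $E_{f}$ has the
basis
\begin{equation}\label{eq basis}
\beta\,\partial_{y_{1}},\ \partial_{y_{2}},\ \ldots,\ \partial_{y_{n}}.
\end{equation}

\begin{definition}
The \textbf{defect} of an admissible morphism $f$ is $\delta(f)=\delta(E_{f})$.
\end{definition}

\subsection{Complete intersection curves}

Let $\Gamma$ be a boundary such that $K_{Y}+\Gamma$ is pseudo-effective and
$\Gamma-\Delta$ is effective without components in $D$. Let
$\phi:Y\dashrightarrow W$ be a birational contraction and $A$ an ample
$\QQ$-Cartier divisor on $W$. Choose a common resolution
$a:\widetilde{Y}\rightarrow Y$, $a^{\prime}:\widetilde{Y}\rightarrow W$ and
define a movable curve class $\alpha$ on $Y$ by
\begin{equation}\label{eq alpha}
M\cdot\alpha=a^{\ast}M\cdot(a^{\prime\ast}A)^{n-1}=\phi_{\ast}M\cdot A^{n-1}
\end{equation}
for all divisors $M$.

Let $\pi:Y^{\prime}\rightarrow Y$ be adapted to $\Gamma$, and let
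$\rho:W^{\prime}\rightarrow W$ be the normalization of $W$ in the function
field of $Y^{\prime}$. The smooth open set $\rho^{-1}(W^{\circ})$ has a
complement of codimension at least two in $W^{\prime}$, and it is at the same
time an open subset of $Y^{\prime}$. Extend $\Omega_{\Gamma}$ from this set to
a reflexive sheaf $\mathcal{G}$ on $W^{\prime}$. A torsion free quotient
$\mathcal{Q}$ of $\mathcal{G}$ agrees on $\rho^{-1}(W^{\circ})$ with a torsion
free quotient $\mathcal{Q}^{\prime}$ of $\Omega_{\Gamma}$. The projection
formula and Theorem \ref{thm CP} give
\[
c_{1}(\mathcal{Q})\cdot(\rho^{\ast}A)^{n-1}
=\phi_{\ast}\pi_{\ast}c_{1}(\mathcal{Q}^{\prime})\cdot A^{n-1}
=c_{1}(\mathcal{Q}^{\prime})\cdot\pi^{\ast}\alpha\geq0.
\]
So all Harder-Narasimhan slopes of $\mathcal{G}$ with respect to the ample
divisor $\rho^{\ast}A$ are non-negative.

Fix a large and divisible $l$ and let $C$ be a general complete intersection of
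$n-1$ members of $|l\rho^{\ast}A|$. If $n=1$, take $C=W^{\prime}$. The curve
$C$ is smooth and connected, lies in $\rho^{-1}(W^{\circ})\subset Y^{\prime}$,
is not contained in $\pi^{-1}(\supp\Gamma)$, and avoids any given subset of
codimension two. Therefore $f=\pi|_{C}$ is admissible. By (\ref{eq alpha}) its
class is a fixed positive multiple of $\alpha$.

Theorem \ref{thm Flenner}, applied to the Harder-Narasimhan quotients of
$\mathcal{G}$, shows that $\Omega_{\Gamma}|_{C}$ is an iterated extension of
semistable bundles of non-negative degree. So all its quotients have
non-negative degree, and all its subsheaves have degree at most
$\deg\Omega_{\Gamma}|_{C}=\deg f^{\ast}(K_{Y}+\Gamma)$. Comparing
(\ref{eq basis}) with the local basis of $\Omega_{\Gamma}$, we see that
$E_{f}^{\ast}\subset\Omega_{\Gamma}|_{C}$. The general curves $C$ cover a dense
open subset of $W^{\prime}$, hence:

\begin{proposition}\label{prop defect}
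Through every point of a dense open subset of $Y$ there is an admissible
morphism $f:C\rightarrow Y$ with
\[
\delta(f)\leq\deg f^{\ast}(K_{Y}+\Gamma).
\]
The genus of $C$ and the class $f_{\ast}[C]$ do not depend on the point, and
$f_{\ast}[C]$ is a positive multiple of $\alpha$.
\end{proposition}

\subsection{The choice of the contraction}

Write $L_{t}=K_{Y}+\Delta+tH$, and let $t>0$ be a rational number such that
$L_{t}$ is big. For $e\gg0$ and a general $D_{0}\in|eH|$, the boundary
$\Gamma=\Delta+\frac{t}{e}D_{0}$ satisfies the assumptions above, and
$K_{Y}+\Gamma\sim_{\QQ}L_{t}$.

For a small rational $\eta>0$ the divisor $tH+\eta\Delta$ is ample. So
$\Delta+tH=(1-\eta)\Delta+(tH+\eta\Delta)$ is also $\QQ$-linearly equivalent to
a boundary with coefficients less than $1$. By Theorem \ref{thm BCHM} there is
a birational contraction $\phi$ such that $A=\phi_{\ast}L_{t}$ is ample and
$A^{n}=\vol(L_{t})$. For the class (\ref{eq alpha}) we get
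\[
L_{t}\cdot\alpha=A^{n},\qquad H\cdot\alpha\geq(H^{n})^{1/n}(A^{n})^{(n-1)/n},
\]
where the second relation is the Khovanskii-Teissier inequality
\cite[Thm. 1.6.1]{Laz} for the nef divisors $a^{\ast}H$ and $a^{\prime\ast}A$.
Proposition \ref{prop defect} now gives:

\begin{proposition}\label{prop volume}
Let $t>0$ be rational with $L_{t}$ big. Through every point of a dense open
subset of $Y$ there is an admissible morphism $f$ with
\[
\frac{\delta(f)}{\deg f^{\ast}H}\leq\left(\frac{\vol(L_{t})}{H^{n}}\right)^{1/n}.
\]
\end{proposition}

\section{The lifting construction\label{Sec lifting}}

\subsection{Setup\label{Sec setup}}

In this section $Y$ is rationally connected. So there is a very free rational
curve $R:\PP^{1}\rightarrow Y$, that is, $R^{\ast}T_{Y}$ is ample
\cite[Sec. IV.3]{Kol}. We fix $R$ and put
\[
c=2\,D\cdot R.
\]

In order to have embedded rational curves, we work on $P=Y\times\PP^{1}$ and
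denote the pullbacks of $H$ and $D_{j}$ to $P$ by the same letters. The map
$(R,\operatorname{id})$ is a very free embedding into $P$. Let
$\mathcal{R}\subset\operatorname{Mor}(\PP^{1},P)$ be a connected open
neighborhood of it, consisting of very free embeddings. For
$\tau\in\mathcal{R}$ we have $H^{1}(\PP^{1},\tau^{\ast}T_{P}(-2))=0$. So the
morphism
\[
\jmath:\mathcal{R}\rightarrow T_{P},\qquad
\tau\mapsto(\tau(0),\tau^{\prime}(0))
\]
to the total space of the tangent bundle is smooth, and its image is open. Let
$Y^{\circ}$ be the dense open set of all points of $Y\setminus D$ which lie
under this image.

Consider an admissible morphism $f:C\rightarrow Y$ from a curve of genus $g$,
and a point $x_{0}\in C$ with $f(x_{0})\in Y^{\circ}$. Choose
$\tau_{0}\in\mathcal{R}$ and $s\in\PP^{1}$ with $\tau_{0}(0)=(f(x_{0}),s)$. We
write $\tilde{f}=(f,s):C\rightarrow P$. The bundle defined by (\ref{eq Ef}) for
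$\tilde{f}$ is $E=E_{f}\oplus\OO_{C}$. It has rank $n+1$, and
$\delta(E)=\delta(f)$.

Put $\mu_{j}=m_{j}$ if $m_{j}<\infty$, and $\mu_{j}=1$ otherwise. Then
$f^{\ast}D_{j}=\mu_{j}Q_{j}$ with effective divisors $Q_{j}$, which are
pairwise disjoint and do not contain $x_{0}$.

\subsection{Reduction modulo $p$}

All these data have models over a finitely generated subring
$\Lambda\subset\CC$, which we denote by the same letters. After localizing
$\Lambda$ we may assume the following.

\begin{itemize}
\item The $\mu_{j}$ are invertible, and $P$, the $D_{j}$ and $C$ are smooth and
projective over $\Lambda$, the curve $C$ with geometrically connected fibers.

\item The $Q_{j}$ and $x_{0}$ are pairwise disjoint relative Cartier divisors
with $\tilde{f}^{\ast}D_{j}=\mu_{j}Q_{j}$. So the formation of $E$ commutes
with base change.

\item The Harder-Narasimhan filtration of $E^{\ast}$ extends to a filtration by
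subbundles whose quotients are semistable on all geometric fibers. This is
possible as semistability is an open condition.

\item The morphism $\jmath$ is smooth and $\tau_{0}\in\mathcal{R}(\Lambda)$.
All geometric points of $\mathcal{R}$ are very free embeddings, on which $H$
and $D_{j}$ have degrees $H\cdot R$ and $D_{j}\cdot R$.
\end{itemize}

The ring $\Lambda$ maps to a number field, in which infinitely many primes
split. So for infinitely many primes $p$ there is a homomorphism
$\Lambda\rightarrow\mathbb{F}_{p}$. Fix one, let
$k=\overline{\mathbb{F}}_{p}$, and let $F:C_{k}\rightarrow C_{k}$ be the
relative Frobenius. As $x_{0}$ and $Q_{j}$ are defined over $\mathbb{F}_{p}$,
the map
\[
\varphi=\tilde{f}_{k}\circ F:C_{k}\rightarrow P_{k}
\]
satisfies $\varphi(x_{0})=\tilde{f}(x_{0})$ and
$\varphi^{\ast}D_{j}=\mu_{j}\,pQ_{j}$. Since $F$ is flat, the bundle defined by
(\ref{eq Ef}) for $\varphi$ is $F^{\ast}E_{k}$. We put
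\[
\mathcal{E}=F^{\ast}E_{k}(-x_{0})\subset\varphi^{\ast}T_{P}.
\]
This inclusion is an equality outside the finite set
$\Sigma=\{x_{0}\}\cup\bigcup_{j}\supp Q_{j}\subset C_{k}$. By Lemma
\ref{lem frobenius}, the number $r=2\,h^{1}(C_{k},\mathcal{E})$ satisfies
\begin{equation}\label{eq r}
r\leq2p\,\delta(f)+4g(n+1)^{2}.
\end{equation}

\subsection{The comb}

Let $\Theta$ be the set of all $(x,v)$ in the total space of
$\varphi^{\ast}T_{P}$ with $x\notin\Sigma$ and
$(\varphi(x),v)\in\jmath(\mathcal{R}_{k})$. The second condition is open, and
it holds at a point over $x_{0}$ because of $\tau_{0}$. So $\Theta$ is open and
dense.

For a finite set $I$ of pairs $(x_{i},v_{i})\in\Theta$ with distinct $x_{i}$,
let $\mathcal{E}_{I}$ be the sheaf of rational sections of $\mathcal{E}$ which
are regular except for at most a simple pole in the direction $v_{i}$ at each
$x_{i}$. If we add one more pair $(x,v)$ to $I$, then
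\[
H^{1}(C_{k},\mathcal{E}_{I})^{\ast}
=H^{0}(C_{k},\mathcal{E}_{I}^{\ast}\otimes\omega_{C_{k}})
\]
is replaced by the subspace of those sections whose value at $x$ annihilates
$v$. A non-zero section does not annihilate a general $(x,v)\in\Theta$. So a
general pair lowers $h^{1}$ by one, unless it is zero already.

Thus there are two sets $I_{1}$ and $I_{2}$ of $r/2$ pairs each, over $r$
distinct points of $C_{k}$, with
$H^{1}(\mathcal{E}_{I_{1}})=H^{1}(\mathcal{E}_{I_{2}})=0$. Let
$I=I_{1}\cup I_{2}$. After removing any one pair, $I$ still contains $I_{1}$ or
$I_{2}$, so
\begin{equation}\label{eq vanishing}
H^{1}(\mathcal{E}_{I})=0\quad\text{and}\quad
H^{1}(\mathcal{E}_{I\setminus\{(x_{i},v_{i})\}})=0\ \text{ for all }i.
\end{equation}

Choose $\tau_{i}\in\mathcal{R}(k)$ with
$\jmath(\tau_{i})=(\varphi(x_{i}),v_{i})$ and consider
\[
Z=Z_{0}\cup R_{1}\cup\ldots\cup R_{r}\subset(C\times P)_{k},
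\]
where $Z_{0}\cong C_{k}$ is the graph of $\varphi$ and
$R_{i}=\{x_{i}\}\times\tau_{i}(\PP^{1})$. This is a connected nodal curve, in
particular a local complete intersection. Let $N_{Z}$ be its normal bundle.

At a node, $Z$ is given by $z_{1}z_{2}=z_{3}=\ldots=z_{n+2}=0$. This
description shows two facts in any characteristic, compare
\cite[Lemma 2.6]{GHS}. First, the restriction of $N_{Z}$ to a component
consists of the sections of the normal bundle of that component which may have
a simple pole at each node, in the direction of the other branch. Second, the
first order deformation given by a section of $N_{Z}$ smooths a node exactly if
this pole occurs.

The normal bundle of $Z_{0}$ is $\varphi^{\ast}T_{P}$. Regard $\Sigma$ as a
subset of $Z_{0}$, and let $\mathcal{N}\subset N_{Z}$ be the subsheaf which
equals $N_{Z}$ outside $\Sigma$ and $\mathcal{E}$ near $\Sigma$. Then we have an
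exact sequence
\[
0\rightarrow\bigoplus\nolimits_{i}N_{Z}|_{R_{i}}(-1)\rightarrow\mathcal{N}
\rightarrow\mathcal{E}_{I}\rightarrow0.
\]
The normal bundle of $R_{i}$ is globally generated, and it is a subsheaf of
full rank of $N_{Z}|_{R_{i}}$. So the sheaf on the left has no first
cohomology, and $H^{0}(\mathcal{N})\rightarrow H^{0}(\mathcal{E}_{I})$ is
surjective. By (\ref{eq vanishing}), for each $i$ some section of
$\mathcal{E}_{I}$ has a pole at $x_{i}$. A general section has a pole at every
$x_{i}$, hence:

\begin{lemma}\label{lem comb}
$H^{1}(Z,\mathcal{N})=0$, and some element of $H^{0}(Z,\mathcal{N})$ smooths
all nodes of $Z$ to first order.
\end{lemma}

\subsection{The parameter scheme}

For a $\Lambda$-scheme $B$ consider tuples $(\mathcal{Z},(\mathcal{Q}_{j}))$,
where $\mathcal{Z}\subset(C\times P)_{B}$ is a closed subscheme, flat over $B$
with the Hilbert polynomial of $Z$, and $\mathcal{Q}_{j}\subset C_{B}$ is a
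relative effective Cartier divisor of degree $p\deg Q_{j}$. We impose the
following conditions.

\begin{enumerate}
\item The projection $\mathcal{Z}\rightarrow C_{B}$ is an isomorphism over a
neighborhood of $x_{0}\cup\bigcup_{j}\mathcal{Q}_{j}$. Over this neighborhood
$\mathcal{Z}$ is then the graph of a morphism $\psi$ to $P$.

\item $\psi(x_{0})=\tilde{f}(x_{0})$.

\item The pullback under $\psi$ of the equation of $D_{j}$ vanishes on
$\mu_{j}\mathcal{Q}_{j}$.

\item If $m_{j}=\infty$, then $\mathcal{Q}_{j}=pQ_{j}$.
\end{enumerate}

The first condition is open, by the fiberwise criterion of flatness. The others
are closed, as $\mu_{j}\mathcal{Q}_{j}$ is finite and flat over $B$. So these
tuples are parametrized by a locally closed subscheme $\mathcal{M}$ of a
product of relative Hilbert schemes over $\Lambda$. It has the $k$-point
$z=(Z,(pQ_{j}))$. Note that nothing is required at the points where the $R_{i}$
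meet $D$.

Let $B\subset B^{\prime}$ be a small extension of local Artin $\Lambda$-schemes
with residue field $k$ and ideal $J\cong k$. Let
$(\mathcal{Z},(\mathcal{Q}_{j}))\in\mathcal{M}(B)$ reduce to $z$. Since $Z$ is
a local complete intersection, the local liftings of $\mathcal{Z}$ to
$B^{\prime}$ form a torsor under $N_{Z}\otimes J$. The conditions above concern
only the germs of a lifting at the points $x\in\Sigma$, where it is the graph
of a lifting $\psi^{\prime}$ of $\psi$. We determine the germs which are
allowed.

At $x_{0}$ they form a coset of
$\varphi^{\ast}T_{P}(-x_{0})_{x_{0}}\otimes J=\mathcal{N}_{x_{0}}\otimes J$.

At $x\in\supp Q_{j}$ choose \'{e}tale coordinates $y_{1},\ldots,y_{n+1}$ on
$P_{B^{\prime}}$ with $D_{j}=\{y_{1}=0\}$. To lift $\psi$ means to lift the
functions $\psi^{\ast}y_{1},\ldots,\psi^{\ast}y_{n+1}$, and only the first of
them is constrained. Write $\mu=\mu_{j}$ and let $u$ be a local equation of
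$\mathcal{Q}_{j}$. Then
\[
\psi^{\ast}y_{1}=w\,u^{\mu},
\]
and $w$ is a unit, because $\varphi^{\ast}D_{j}=\mu\,pQ_{j}$. Fix liftings
$w^{\prime}$ and $u^{\prime}$, where $u^{\prime}$ is an equation of $pQ_{j}$ if
$m_{j}=\infty$. Denote the reductions to $k$ by $\bar{w}$ and $\bar{u}$. As $u$
is not a zero divisor, the allowed liftings of the divisor and the function are
given by the equation $u^{\prime}+\xi$ and by
\[
\psi^{\prime\ast}y_{1}=(w^{\prime}+\zeta)(u^{\prime}+\xi)^{\mu}
=w^{\prime}u^{\prime\mu}+\zeta\,\bar{u}^{\mu}
+\mu\,\bar{w}\,\bar{u}^{\mu-1}\xi,
\]
where $\xi,\zeta\in\OO_{C_{k},x}\otimes J$, and $\xi=0$ if $m_{j}=\infty$.

\begin{itemize}
\item If $m_{j}<\infty$, then $\mu$ is invertible, and the allowed functions
form a coset of $(\bar{u}^{\mu-1})\otimes J$. The function determines $\xi$
modulo $\bar{u}$, so it determines the lifting of $\mathcal{Q}_{j}$ at $x$.

\item If $m_{j}=\infty$, the allowed functions form a coset of
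$(\bar{u})\otimes J$.
\end{itemize}

In both cases the ideal is that of $\varphi^{\ast}\Delta_{j}$. By
(\ref{eq basis}) the allowed germs form a coset of $\mathcal{N}_{x}\otimes J$.

So the liftings of the given point to $\mathcal{M}(B^{\prime})$ are the global
sections of a torsor under $\mathcal{N}\otimes J$. This torsor is trivial by
Lemma \ref{lem comb}, and the infinitesimal criterion of smoothness gives:

\begin{lemma}\label{lem smooth}
$\mathcal{M}$ is smooth over $\Lambda$ at $z$, and the tangent space of
$\mathcal{M}_{k}$ at $z$ is $H^{0}(Z,\mathcal{N})$.
\end{lemma}

\subsection{Smoothing and lifting}

By Lemmas \ref{lem comb} and \ref{lem smooth} there is a smooth curve through
$z$ in $\mathcal{M}_{k}$ along which all nodes are smoothed to first order. If
$r=0$, this step is not needed. A general point of this curve corresponds to a
smooth connected curve of degree one over $C_{k}$, that is, to the graph of a
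morphism $C_{k}\rightarrow P_{k}$.

In the connected component of $\mathcal{M}$ containing $z$, consider the points
which correspond to graphs and at which $\mathcal{M}$ is smooth over $\Lambda$.
They form an open set, which we have just seen to be non-empty. Its image in
$\Spec\Lambda$ is open, so it contains the generic point. Therefore this set
has a $\CC$-point over the given inclusion $\Lambda\subset\CC$. Projecting from
$P$ to $Y$, we obtain a morphism $f_{p}:C\rightarrow Y$ over $\CC$, together
with divisors $\mathcal{Q}_{j}$ on $C$.

We have $f_{p}(x_{0})=f(x_{0})\notin D$. Degrees are constant in a connected
flat family, so
\[
\deg f_{p}^{\ast}H=p\deg f^{\ast}H+r\,H\cdot R,\qquad
\deg f_{p}^{\ast}D_{j}=p\deg f^{\ast}D_{j}+r\,D_{j}\cdot R.
\]
Thus $f_{p}^{\ast}D_{j}-\mu_{j}\mathcal{Q}_{j}$ is an effective divisor of
degree $r\,D_{j}\cdot R$. Let $S_{p}$ be the union of the supports of these
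divisors and of the $Q_{j}$ with $m_{j}=\infty$. Then $(C,S_{p},f_{p})$ is a
punctured $\Delta$-curve with $|S_{p}|\leq\deg f^{\ast}D+r\,D\cdot R$.
Inserting (\ref{eq r}), we have proved:

\begin{proposition}\label{prop lifting}
Let $Y$ be rationally connected, with $c$ and $Y^{\circ}$ as in Section
\ref{Sec setup}. Let $f:C\rightarrow Y$ be admissible and
$f(x_{0})\in Y^{\circ}$. For infinitely many primes $p$ there is a punctured
$\Delta$-curve $(C,S_{p},f_{p})$ with $f_{p}(x_{0})=f(x_{0})$ and
\begin{align*}
\deg f_{p}^{\ast}H&\geq p\deg f^{\ast}H,\\
|S_{p}|&\leq c\,p\,\delta(f)+\deg f^{\ast}D+2c\,g(C)(n+1)^{2}.
\end{align*}
\end{proposition}

\section{Hyperbolicity and general type\label{Sec theorems}}

\subsection{Orbifolds on rationally connected manifolds}

Let $Y$ be rationally connected and $(Y,\Delta)$ be $\varepsilon$-hyperbolic.
Take a rational $t>0$ such that $L_{t}=K_{Y}+\Delta+tH$ is big. Choose a point
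of $Y^{\circ}\setminus\Xi$ in the open set of Proposition \ref{prop volume},
and let $f$ be the admissible morphism through this point. The curves $f_{p}$
of Proposition \ref{prop lifting} pass through the same point, so
\[
\varepsilon\,p\deg f^{\ast}H\leq\chi(C,S_{p})+b\leq c\,p\,\delta(f)+O(1),
\]
where the last term does not depend on $p$. Letting $p$ tend to infinity gives
\[
\varepsilon^{n}H^{n}\leq c^{n}\vol(L_{t}).
\]
Let $t_{0}=\inf\{t\geq0\mid L_{t}\text{ is big}\}$. The inequality holds for
all rational $t>t_{0}$, so by continuity it holds for $t_{0}$. In particular
$L_{t_{0}}$ is big. Bigness is an open condition, so $t_{0}=0$, hence:

\begin{theorem}\label{thm rc}
Let $(Y,\Delta)$ be an orbifold with $Y$ rationally connected of dimension $n$.
If it is pseudo-algebraically hyperbolic, then it is of general type. If it is
$\varepsilon$-hyperbolic and $R$ is a very free rational curve on $Y$, then
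\[
(2\,D\cdot R)^{n}\vol(K_{Y}+\Delta)\geq\varepsilon^{n}H^{n}.
\]
\end{theorem}

\subsection{Orbifolds on arbitrary manifolds}

Now let $(Y,\Delta)$ be any pseudo-algebraically hyperbolic orbifold. We claim
that $K_{Y}+(1-\eta)\Delta$ is pseudo-effective for some $\eta>0$. If $Y$ is
not uniruled, then $K_{Y}$ is pseudo-effective by \cite{BDPP}, and the claim is
clear.

Otherwise, let $Y\dashrightarrow V$ be the maximal rationally connected
fibration, with $V$ smooth and projective. It restricts to a proper morphism
from a dense open set $Y_{0}\subset Y$ onto an open subset of $V$
\cite[Sec. IV.5]{Kol}. The manifold $V$ is not uniruled by \cite{GHS}, so
$K_{V}$ is pseudo-effective by \cite{BDPP}.

A very general fiber $Y_{v}$ is a rationally connected manifold of positive
dimension. It is transversal to the strata of $D$ and not contained in $\Xi$.
So $(Y_{v},\Delta|_{Y_{v}})$ is a pseudo-algebraically hyperbolic orbifold, and
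$K_{Y_{v}}+\Delta|_{Y_{v}}$ is big by Theorem \ref{thm rc}. Then
$K_{Y}+(1-\eta)\Delta$ is big on $Y_{v}$ for a small rational $\eta>0$. As $v$
is very general, it is big on a general fiber.

Choose a birational morphism $Y_{1}\rightarrow Y$ from a projective manifold,
which is an isomorphism over $Y_{0}$, such that $h:Y_{1}\rightarrow V$ is a
morphism and the strict transform $\Gamma_{1}$ of $(1-\eta)\Delta$ is a
boundary. By Theorem \ref{thm relative}, the divisor
\[
K_{Y_{1}}+\Gamma_{1}=(K_{Y_{1}/V}+\Gamma_{1})+h^{\ast}K_{V}
\]
is pseudo-effective. Its pushforward to $Y$ is $K_{Y}+(1-\eta)\Delta$, which
proves the claim. Adding $\eta\Delta$ again, we obtain:

\begin{theorem}\label{thm big}
If $(Y,\Delta)$ is pseudo-algebraically hyperbolic, then $K_{Y}+(1-\eta)\Delta$
is pseudo-effective for some $\eta>0$. In particular:
\begin{enumerate}
\item If $\Delta$ is big, then $(Y,\Delta)$ is of general type.
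\item If $\Delta\neq0$, then $K_{Y}+\Delta$ is not numerically trivial.
\end{enumerate}
\end{theorem}

\subsection{Galois covers\label{Sec galois}}

Let $X$ be a projective manifold, $G\subset\operatorname{Aut}(X)$ a finite
group and $q:X\rightarrow W=X/G$ the quotient map. Let $W_{j}$ be the
components of the branch divisor, $m_{j}$ their ramification indices, and
$\Delta_{W}=\sum(1-1/m_{j})W_{j}$. The variety $W$ is $\QQ$-factorial,
$q^{\ast}\Delta_{W}$ is the ramification divisor, and
$K_{X}=q^{\ast}(K_{W}+\Delta_{W})$. The pair $(W,\Delta_{W})$ is Kawamata log
terminal \cite[Prop. 5.20]{KM}.

Let $W^{\circ}$ be the complement of the singular loci of $W$ and of
$\supp\Delta_{W}$. Choose a log resolution $\nu:Y\rightarrow W$ which is an
isomorphism over $W^{\circ}$ and for which $\nu^{-1}(W\setminus W^{\circ})$ is
a divisor. Define an orbifold $(Y,\Delta)$ by giving the strict transform of
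$W_{j}$ the multiplicity $m_{j}$, and every exceptional divisor the
multiplicity $\infty$. Then
\begin{equation}\label{eq crepant}
K_{Y}+\Delta=\nu^{\ast}(K_{W}+\Delta_{W})+N_{1}
\end{equation}
with $N_{1}$ effective and exceptional. So $K_{Y}+\Delta$ is big if and only if
$K_{X}$ is big. Fix an ample divisor $A$ on $W$. After replacing it by a
multiple, we have $\nu^{\ast}A\sim H+N_{2}$ with $N_{2}$ effective.

Let $(C,S,f)$ be a punctured $\Delta$-curve with $f(C)\not\subset\supp N_{2}$.
Let $C^{\prime}$ be the normalization of a component of $C\times_{W}X$ which
dominates $C$, say with degree $d\leq|G|$, and let
$f^{\prime}:C^{\prime}\rightarrow X$ be the induced map. For $x\notin S$ the
point $\nu(f(x))$ lies in $W^{\circ}$. Near this point $q$ is either
unramified, by purity, or analytically a disjoint union of the covers which
extract an $m_{j}$-th root of the equation of $W_{j}$. In the second case the
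order of this equation at $x$ is divisible by $m_{j}$. So
$C^{\prime}\rightarrow C$ is unramified outside $S$, and
\begin{equation}\label{eq cover}
2g(C^{\prime})-2\leq d\,\chi(C,S),\qquad
\deg f^{\prime\ast}q^{\ast}A\geq d\deg f^{\ast}H.
\end{equation}

The divisor $q^{\ast}A$ is ample. If $X$ is pseudo-algebraically hyperbolic
with exceptional set $\Xi$, then (\ref{eq cover}) shows that $(Y,\Delta)$ is
pseudo-algebraically hyperbolic with exceptional set
$\nu^{-1}(q(\Xi))\cup\supp N_{2}$. If $W$ is rationally connected, so is $Y$.
If $q^{\ast}\Delta_{W}$ is big, so is $\Delta$, because its support contains
that of $\nu^{\ast}\Delta_{W}$. From Theorems \ref{thm rc} and \ref{thm big} we
conclude:

\begin{theorem}\label{thm galois}
Let $X$ be a projective manifold and $G\subset\operatorname{Aut}(X)$ a finite
group. Suppose that $X/G$ is rationally connected, or that the ramification
divisor of $X\rightarrow X/G$ is big. If $X$ is pseudo-algebraically
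hyperbolic, then $X$ is of general type.
\end{theorem}

\subsection{The Calabi-Yau case}

Let $Y$ be rationally connected and $K_{Y}+\Delta\equiv0$. Apply Proposition
\ref{prop defect} with $\Gamma=\Delta$ and $\phi=\operatorname{id}$. It gives
admissible morphisms of fixed genus and class with $\delta(f)=0$. So the bound
for $|S_{p}|$ in Proposition \ref{prop lifting} depends neither on $p$ nor on
the point.

In the situation of Section \ref{Sec galois}, suppose that $K_{X}\equiv0$ and
that $W$ is rationally connected. By (\ref{eq crepant}) we have
$K_{Y}+\Delta\equiv N_{1}$. This divisor is pseudo-effective and has degree
zero on the class $\alpha$ defined by $\phi=\nu$ and $A$. So Proposition
\ref{prop defect} again gives $\delta(f)=0$, and $\chi(C,S_{p})$ is bounded. We
can choose $C^{\prime}$ through any point of $X$ over $\nu(f(x_{0}))$, and
(\ref{eq cover}) bounds its genus. Hence:

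\begin{theorem}\label{thm cy}
\begin{enumerate}
\item Let $Y$ be rationally connected and $K_{Y}+\Delta\equiv0$. There are
integers $g$ and $s$ such that through every point of a dense open subset of
$Y$ there are punctured $\Delta$-curves of genus $g$, with at most $s$
punctures, and of arbitrarily large degree.

\item Let $X$ be a projective manifold with $K_{X}\equiv0$, and
$G\subset\operatorname{Aut}(X)$ a finite group such that $X/G$ is rationally
connected. There is an integer $g$ such that through every point of a dense
open subset of $X$ there are morphisms of arbitrarily large degree from smooth
projective curves of genus at most $g$.
\end{enumerate}
\end{theorem}

\section{Examples\label{Sec examples}}

\begin{example}
Let $Y=\PP^{n}$ and let $H$ be a hyperplane. Rousseau \cite[Sec. 4]{Rou} shows
that $(\PP^{n},\Delta)$ is algebraically hyperbolic if the $D_{j}$ are very
general and $\deg\Delta>2n$. Taking for $R$ a line, Theorem \ref{thm rc} shows
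for every simple normal crossing divisor $D$ and all multiplicities that
$\varepsilon$-hyperbolicity implies
\[
\deg\Delta\geq n+1+\frac{\varepsilon}{2\deg D}.
\]
\end{example}

\begin{example}
Let $Y$ be a Fano manifold with $-K_{Y}\sim(m-1)L$, and $X$ the cyclic cover of
degree $m$ branched along any smooth member of $|mL|$. Then $K_{X}\sim0$, and
Theorem \ref{thm cy} applies. This includes all smooth hypersurfaces
\[
\{x_{n+1}^{n+2}=h(x_{0},\ldots,x_{n})\}\subset\PP^{n+1}.
\]
The expected dimension of a space of maps from curves of genus $g$ to $X$ is
$(n-3)(1-g)$. For $n\geq4$ and $g\geq2$ it is negative, so a dimension count on
$X$ does not produce such curves.
\end{example}

\begin{example}
Let $n\geq2$ and let $Y\rightarrow\PP^{1}$ be the blowup of $\PP^{n}$ in the
base locus of a general pencil of hypersurfaces of degree $n+1$. Let $\Delta=D$
consist of $e\geq3$ smooth fibers. Then $K_{Y}+\Delta$ is linearly equivalent
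to $e-1$ fibers, so it is not big. By Theorem \ref{thm rc} the pair is not
pseudo-algebraically hyperbolic. Here the boundary is not big, and
$Y\setminus D$ is a family of compact Calabi-Yau varieties over a hyperbolic
curve.
\end{example}

\section{Perspectives\label{Sec perspectives}}

\subsection{Manifolds without symmetries}

Section \ref{Sec defect} and the bound (\ref{eq r}) do not use rational
connectedness. So on any orbifold which is not of general type, the reductions
modulo $p$ carry curves whose Euler characteristic and number of obstructions
are small compared to the degree. Rational connectedness enters when the
obstructions are removed, as the attached curves must be unobstructed
themselves. We have no substitute for them on a Calabi-Yau manifold of large
dimension without symmetries, and Conjecture \ref{conj} remains open there.

\subsection{The constant}

The constant $2\,D\cdot R$ in Theorem \ref{thm rc} is not optimal, since each
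attached curve is used to remove at most one obstruction. Vojta's conjectured
inequality bounds $\deg f^{\ast}(K_{Y}+\Delta)$ in terms of $\chi(C,S)$. One
may ask whether, accordingly, $2\,D\cdot R$ can be replaced by a constant which
depends only on $n$.

\end{document}
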